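# Reflection positivity forces the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an ergodic gradient field on $\mathbb Z^d$, $d\ge2$, with square-integrable increments. We prove that if it is reflection positive in the coordinate and diagonal hyperplanes, then it scales to a multiple of the Gaussian free field (GFF). We also prove that on $\mathbb Z^2$ every equilibrium state of a nearest-neighbour random surface is reflection positive. This gives the GFF limit at zero tilt for arbitrary even potentials of at least linear growth in $d=2$, and for all real-valued convex potentials in every dimension. The limit is non-degenerate for Lipschitz surfaces, and for the solid-on-solid model throughout its delocalised phase.

## 1. Results

Aru and Powell [AP], following [BPR], characterised the continuum GFF by a domain Markov property: in each ball, the field is a harmonic function plus an independent rescaled copy of itself. See also [AW]. They hoped to identify scaling limits of random surfaces without first proving conformal or rotational invariance, and they asked whether harmonicity can be relaxed. We give a criterion that is checked on the lattice. Harmonicity, scaling, isotropy and Gaussianity are all among its conclusions.

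A *gradient field* is a random function $h:\mathbb Z^d\to\mathbb R$ modulo additive constants. A function of $h$ *lives on* $A$ if it depends only on the differences of $h$ within $A$. Write $\tau_xF(h)=F(h(\cdot+x))$.

A *mirror* is a hyperplane $\{\alpha\cdot x=n\}$ with $n\in\mathbb Z$ and $\alpha\in\{e_i,\,e_i\pm e_j\}$. The field is *reflection positive* (RP) if, for every mirror with reflection $\theta$, its law is $\theta$-invariant and
$$\mathbb E[\overline{\theta F}\,F]\ge0\quad\text{for all }F\in L^2\text{ living on }\{\alpha\cdot x\ge n\}.$$
This is a weak Markov property. It holds for a symmetric law under which the two sides of each mirror are independent given the mirror, and it survives weak limits.

For $f\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ put
$$X_R(f)=R^{-d/2}\sum_x f(x/R)\cdot\nabla h(x).$$
Fourier transforms use $e^{ik\cdot x}$, and $dk$ includes a factor $1/2\pi$ per coordinate.

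**Theorem A.** *Let $d\ge2$. Let $h$ be translation invariant, ergodic and RP, with $\mathbb E|\nabla h(0)|^2<\infty$. Then there is $\sigma\in[0,\infty)$ such that $h$ scales to $\sigma$ times the GFF. That is, for every $f$, as $R\to\infty$,*
$$X_R(f)\Longrightarrow N\Big(0,\ \sigma^2\int_{\mathbb R^d}\frac{|k\cdot\hat f(k)|^2}{|k|^2}\,dk\Big),$$
*and the variances converge.*

### Random surfaces

Let $\mathbb S=\mathbb R$ or $\mathbb Z$, with Lebesgue or counting measure. A *potential* is an even measurable function $V:\mathbb S\to(-\infty,\infty]$ with $\int e^{-V}>0$ and $V(s)\ge c|s|-C$ for some $c>0$.

On a finite connected graph $A$, let $H_A=\sum_{xy\subset A}V(h(x)-h(y))$, the sum being over edges. Let $\gamma_A=Z(A)^{-1}e^{-H_A}dh$ on $\mathbb S^A$ modulo constants. An *equilibrium state* is a translation-invariant law whose relative entropy with respect to $\gamma_{[0,n]^d}$ is $o(n^d)$. These are the minimisers of the specific free energy. If $V$ is a finite convex function plus a bounded one, they include all ergodic zero-tilt gradient Gibbs measures of finite specific free energy [S, Ch. 6].

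**Theorem B.** *Let $d=2$ and let $V$ be any potential. Every equilibrium state is RP. Hence every ergodic equilibrium state with square-integrable increments scales to $\sigma$ times the GFF.*

*Such states always exist, and square-integrability is automatic if $V(s)\ge cs^2-C$. If $\mathbb S=\mathbb R$ and $e^{-V}$ is continuous almost everywhere, then $\sigma>0$ for at least one such state.*

**Theorem C.** *Let $d\ge2$. If $V$ has only one equilibrium state, this state is the limit of periodic boundary conditions and scales to $\sigma$ times the GFF. This applies in the following cases.*

1. *$\mathbb S=\mathbb R$ and $V$ is convex, possibly with hard constraints. Then $\sigma>0$.*
2. *$\mathbb S=\mathbb Z$, $d=2$, and $V$ is convex with $V(1)<\infty$. Then $\sigma>0$ if $V$ is super-Gaussian and delocalising.*

As in [L], a finite convex $V$ is *super-Gaussian* if its second difference is non-increasing on $\mathbb Z_{\ge0}$. It is *delocalising* if the variance of $h(0)$ under zero boundary conditions diverges with the box. The super-Gaussian potentials include $\beta|s|^a$ for $1\le a\le2$.

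**Corollary D.** *The field $R^{-(d+2)/2}\sum_x h(x)\delta_{x/R}$ converges in finite-dimensional distributions to a non-zero multiple of the GFF when*

1. *$h$ is the spin of the critical nearest-neighbour Ising model in any dimension $d\ge5$;*
2. *$h$ is the spin component transverse to the magnetisation in the XY model, for $d\ge3$ and any temperature with positive spontaneous magnetisation.*

### Previous results

For real heights, the GFF limit was known for $0<c\le V''\le C$ [NS, GOS], for mixtures of Gaussians [BS], for the continuous solid-on-solid model [ArW], and in perturbative regimes. The broadest non-perturbative result is that of Buchholz, Cotar and Schweiger [BCS]. They assume that $V''$ is bounded and $V'(s)\ge cs$ for $s\ge0$, and obtain a possibly anisotropic GFF at zero tilt. They also record the conjecture that the limit is a multiple of the GFF for general $V$.

For integer heights, the results concern particular models. They include the discrete Gaussian model at high temperature [BaPR] and the six-vertex model with $\sqrt3\le c\le2$ [DKLM]. The recent preprints [O] treat the whole rough phase of the discrete Gaussian model, the six-vertex model with $0<c\le2$, the critical XY model, and integer and real Lipschitz functions on the triangular lattice. Several of these works use reflection positivity together with model-specific input.

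Lammers [L] conjectured a non-degenerate GFF limit for every delocalising super-Gaussian potential. Theorem C(2) proves this for the unique zero-tilt equilibrium state. He phrases the conjecture through zero boundary conditions and also conjectures analyticity of $\sigma$; we address neither point.

Qiu [Q] recently showed that the two families of mirrors force isotropy of subsequential limits of non-negative two-point functions on $\mathbb Z^3$. Section 2 uses the same two families, with a concavity argument that also gives the asymptotics. The spectral representation there is classical; see [ADC]. Section 3 adapts the resolvent idea of Kipnis and Varadhan [KV]. In relativistic field theory, the principle that a free two-point function forces a free field is the Jost–Schroer–Pohlmeyer theorem [P].

We work in infinite volume at zero tilt and do not compute $\sigma$. For non-convex $V$ in $d\ge3$, our result is conditional on uniqueness or on RP.

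## 2. The two-point function

We will use the following observation. Suppose a measure and a bounded function $F$ are $\tau_v$-invariant, and $\alpha\cdot v\ne0$. Then
$$F\text{ has a version living on any prescribed half-space }\{\pm\alpha\cdot x\ge n\}.\tag{2.1}$$
To see this, approximate $F$ by local functions and translate them by multiples of $v$.

**Lemma 1.** *Let $\mu$ be translation invariant and RP. Then $\tau_{e_d}$-invariant functions are invariant under all translations, and almost every ergodic component of $\mu$ is RP.*

*Proof.* Let $F$ be real and as in (2.1), and let $\theta$ be the reflection in a mirror with normal $\alpha$. Then $G=F-\theta F$ lives on one side, so $0\le\mathbb E[G\,\theta G]=-\mathbb EG^2$. Hence $\theta F=F$.

For $v=e_d$, take $\alpha=e_i+e_d$. The reflections in two consecutive mirrors compose to $\tau_\alpha$, which proves the first claim. If $A$ is a translation-invariant event, it is $\theta$-invariant and lives on either side, so $\mu(\cdot\mid A)$ is RP. This proves the second. ∎

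In the rest of Sections 2–4, $h$ is as in Theorem A. By reflection symmetry $\nabla h$ is centred. The spectral theorem and ergodicity give a measure $m$ on $\mathbb T^d\setminus\{0\}$, with $\int|k|^2dm<\infty$ and the symmetries of the cube, such that
$$\mathbb E\Big|\sum_x a(x)h(x)\Big|^2=\int|\hat a|^2\,dm$$
for finitely supported $a$ of sum zero.

The map $\hat a\mapsto\sum a(x)h(x)$ extends to an isometry $\phi\mapsto h[\phi]$ on $L^2(m)$. We call $\phi$ the *symbol*. If $\phi$ does not depend on $k_j$ and $|\phi|\le C\sum_{i\ne j}|e^{ik_i}-1|$, then $h[\phi]$ lives on $\{x_j=0\}$. Put $\boldsymbol\pi=(\pi,\dots,\pi)$.

**Proposition 2.** *On $\mathbb T^d\setminus\{0,\boldsymbol\pi\}$ the measure $m$ has a continuous density $\rho$. We have $|k|^2\rho(k)\le C_d\,\mathbb E|\nabla h(0)|^2$ for $|k|\le1$, and $|k|^2\rho(k)$ has a limit $\sigma^2$ as $k\to0$.*

*Proof.* **Step 1: one direction.** Fix $\alpha$ and write $k=q+s\alpha$ with $q\perp\alpha$. Disintegrate $m$ along the circles $q+\mathbb R\alpha$, omitting the circle through $0$. The conditional measures $m_q(ds)$ are finite.

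Let $a_0,\dots,a_N$ have sum zero, with $a_n$ supported on $\{\alpha\cdot x=n\}$. Reflection positivity gives
$$\int\sum_{n,n'}\overline{\hat a_n(q)}\,\hat a_{n'}(q)\,e^{i(n+n')s}\,dm\ge0 .$$
The $\hat a_n$ approximate arbitrary square-integrable functions on the set of circles. So for almost every circle the bounded sequence $\int e^{ins}dm_q$, $n\ge0$, has a positive semidefinite Hankel matrix. By Hamburger's theorem it is the moment sequence of a positive measure $\nu_q$ on $[-1,1]$. Thus, away from $s\in\pi\mathbb Z$, $m_q$ has density
$$w(s)=\int_{(-1,1)}\frac{1-x^2}{1-2x\cos s+x^2}\,d\nu_q(x).$$
Unless $w\equiv0$, it follows that
$$|(\log w)'|\le 2/|\sin s|,\qquad 1/w\text{ is a concave function of }\cos s.\tag{2.2}$$
The first property holds for each integrand. The second holds because a harmonic mean of positive affine functions is concave.

**Step 2: the density.** Call $\alpha$ *good at $k$* if $k\cdot\alpha/|\alpha|^2\notin\pi\mathbb Z$ and $k\notin\mathbb R\alpha$ in $\mathbb T^d$. For $k\ne0,\boldsymbol\pi$, the good directions span $\mathbb R^d$. If all coordinates are $0$ or $\pi$, use the $e_i\pm e_j$ with $k_i\neq k_j$. Otherwise fix $i$ with $k_i\notin\pi\mathbb Z$, and choose as follows:

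- if $k\in\mathbb Re_i$, use all $e_i\pm e_j$;
- if $k\in\mathbb R(e_i\pm e_j)$, use $e_i$, $e_j$ and the $e_i+e_l$ with $l\ne i,j$;
- in all other cases, use $e_i$ and, for each $j$, a good one of $e_i\pm e_j$.

By (2.2), near $k$ a small translation $y$ therefore changes $m$ by a factor at most $e^{C|y|}$. Mollifying shows that $m$ has a continuous density $\rho$ with the same property. By connectedness, either $\rho\equiv0$ and we are done, or $\rho>0$ everywhere. By continuity, (2.2) then holds for $\rho$ on every line in a direction $\alpha$.

For $|k|\le1$, choose $|k_i|$ maximal and signs with $|k_i\pm k_j|\ge|k_i|$. This gives
$$|\nabla\log\rho(k)|\le C_d/|k|.\tag{2.3}$$
A positive concave function of $u>0$, divided by $u$, is non-increasing. So $(1-\cos s)\rho(s\alpha)$ is non-decreasing on $(0,\pi)$. With (2.3), this gives the stated bound. It also shows that $|k|^2\rho(k)$ has a limit $\sigma_\alpha^2$ as $k\to0$ along $\mathbb R\alpha$. If one of these limits vanishes, (2.3) finishes the proof with $\sigma=0$. Assume that none does.

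**Step 3: isotropy.** By (2.3), the functions $1/(r^2\rho(rk))$ are precompact on $\mathbb R^d\setminus\{0\}$ as $r\to0$. Let $\Gamma$ be a limit, with $\Gamma(0)=0$, and put
$$\delta_\alpha(k)=\Gamma(k)-|k|^2/\sigma_\alpha^2 .$$
Then $\delta_\alpha$ vanishes on $\mathbb R\alpha$ and on its images under the cubic symmetries.

For $q\perp\alpha$, the function $\Gamma(q+s\alpha)$ is concave in $s^2$ by (2.2). By (2.3), it is asymptotic to $|s\alpha|^2/\sigma_\alpha^2$ as $s\to\infty$. The slopes of a concave function are at least its asymptotic slope. Hence
$$s\mapsto\delta_\alpha(q+s\alpha)\text{ is non-decreasing on }[0,\infty).\tag{2.4}$$

Moving the coordinates to zero one at a time gives $\delta_{e_1}\ge0$. Evaluating at $e_1+e_2$ yields $\sigma_{e_1+e_2}\le\sigma_{e_1}$. Conversely, (2.4) gives
$$\delta_{e_1+e_2}(e_1)\ge\delta_{e_1+e_2}\big(\tfrac12(e_1-e_2)\big)=0,$$
so $\sigma_{e_1}\le\sigma_{e_1+e_2}$. Thus all $\sigma_\alpha$ equal one number $\sigma$, and all $\delta_\alpha$ equal one function $\delta\ge0$.

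Finally let $k_1\ge\dots\ge k_d\ge0$. For $j=2,\dots,d$ in turn, move in the direction $e_1-e_j$ until the $j$th coordinate vanishes. By (2.4), $\delta(k)\le\delta(\|k\|_1e_1)=0$. So every limit is $\Gamma=|k|^2/\sigma^2$. ∎

## 3. A central limit theorem from reflection positivity

Fix a coordinate $j$. Let $\tau=\tau_{e_j}$ and let $\theta$ be the reflection in $\{x_j=0\}$. On square-integrable functions living on $\{x_j\ge0\}$, the form $\langle F,G\rangle=\mathbb E[\overline{\theta F}\,G]$ defines a Hilbert space $\mathcal H$.

If $\Phi$ lives on the slab $\{0\le x_j\le1\}$ and $|\Phi|\le1$, then $A:F\mapsto\Phi\,\tau F$ is a contraction of $\mathcal H$. Indeed, its adjoint has the same form, so repeated Cauchy–Schwarz gives
$$\langle AF,AF\rangle\le\langle F,F\rangle^{1-2^{-n}}\langle F,(A^*A)^{2^n}F\rangle^{2^{-n}},$$
and the last bracket is at most $\mathbb E|F|^2$. For $\Phi=1$ we get a self-adjoint contraction $T$.

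Put $r=e^{-1/R}$ and $D_K(z)=K^{-1}\sum_{t=0}^{K-1}z^t$.

**Lemma 3.** *For each $R$, let $\eta=\eta^R$ be real, centred and square integrable, and live on the slab. Put $S_n=\sum_{t=0}^{n-1}\tau^t\eta$ and $\eta^*=\theta\tau^{-1}\eta$. Assume:*

*(i) As $R\to\infty$, $(\tau^t\eta)_t$ converges in law and in second moments to an ergodic stationary sequence. The sum of $K$ consecutive terms of the limit has variance $Ks_K^2$, and $s_K^2\to s^2$.*

*(ii) $\mathbb ES_n^2\le Cn$ uniformly in $R$.*

*(iii) The quantity $B_K=\langle\eta^*,D_K(T)^2(1-rT)^{-1}\eta^*\rangle$ satisfies $\lim_K\limsup_RB_K=0$.*

*Let $w=w_R$ live on $\{x_j\ge0\}$, with $|w|\le1$. If $n/R\to u<\infty$, then for every real $\lambda$,*
$$\mathbb E\big[e^{i\lambda S_n/\sqrt R}\,\tau^nw\big]-e^{-\lambda^2s^2u/2}\,\mathbb Ew\longrightarrow0 .$$

*Proof.* Put $\kappa=\lambda/\sqrt R$, $AF=e^{i\kappa\eta}\tau F$ and $A'F=e^{2i\kappa\eta}\tau F$. For fixed $b>0$ let
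$$v=(1-r^b)\sum_{n\ge0}r^{bn}A^nw .$$
Then $|v|\le1$ and $v-Av=(1-r^b)(w-Av)$. In particular $|v-Av|\le2b/R$ pointwise.

We have the identity
$$(v-\tau v)+(v-A'v)=2(v-Av)-(1-e^{i\kappa\eta})^2\tau v .$$
Pair it with $v$ in $\mathcal H$. Since $\operatorname{Re}\langle v,v-A'v\rangle\ge0$ and $|\langle v,G\rangle|\le\mathbb E|G|$, we get $\langle v,(1-T)v\rangle\le C/R$. Hence
$$\langle v,(1-rT)v\rangle\le C/R.\tag{3.1}$$

Fix $K$. We compute $R\,\mathbb E[v-A^Kv]$ in two ways as $R\to\infty$. First, $v-A^Kv=(1-r^b)\sum_{t<K}A^t(w-Av)$ and $\kappa S_t\to0$, so it equals
$$bK(\mathbb Ew-\mathbb Ev)+o(1).$$
Second, $\mathbb Ev=\mathbb E\tau^Kv$, and $S_K^2$ is uniformly integrable by (i). Expanding $1-e^{i\kappa S_K}$ shows that it equals
$$-i\lambda\sqrt R\,\mathbb E[S_K\tau^Kv]+\tfrac12\lambda^2\,\mathbb E[S_K^2\tau^Kv]+o(1).$$

For the linear term, $\mathbb E[S_K\tau^Kv]=K\langle D_K(T)\eta^*,v\rangle$. By Cauchy–Schwarz and (3.1), its modulus is at most $CK\sqrt{B_K/R}$.

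For the quadratic term, note that $\mathbb E|v-\tau v|\to0$. By stationarity and uniform integrability, we may replace $S_K^2$ by $L^{-1}\sum_{t<L}\tau^tS_K^2$ for any fixed $L$, at a cost $o(1)$. By (i) and the ergodic theorem, this average tends to $Ks_K^2$ in $L^1$ as $R\to\infty$ and then $L\to\infty$. So $\mathbb E[S_K^2\tau^Kv]=Ks_K^2\,\mathbb Ev+o(1)$.

Divide by $K$ and let $K\to\infty$, using (iii). We obtain
$$\mathbb Ev=\frac{b}{b+\lambda^2s^2/2}\,\mathbb Ew+o(1).\tag{3.2}$$

Finally, $\mathbb E[A^nw]=\mathbb E[w\exp(i\kappa\sum_{t=-n}^{-1}\tau^t\eta)]$. By (ii), this is bounded and equicontinuous as a function of $n/R$. Equation (3.2), for all $b>0$, identifies the Laplace transform of every subsequential limit. ∎

We check (ii) and (iii) in Fourier space. Write $\omega=k_j$ and $z=e^{i\omega}$, and let $p$ denote the other coordinates.

**Lemma 4.** *Suppose $\eta^R$ has symbol $\phi_R(p)(1-\zeta(p)z)$, where $0\le\zeta\le1$. Suppose the measures $m_R=|\phi_R|^2|1-\zeta z|^2m$ have bounded mass. Suppose also that on $\{|\omega|\le\pi/2\}$ they have densities $|\phi_R(p)|^2\beta(\omega,p)$, where $\int|\phi_R|^2dp$ and $\beta$ are bounded and $\beta(\omega,p)\to\beta(0,p)$ uniformly as $\omega\to0$. Then (ii) and (iii) hold.*

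*Proof.* The bounded density near $\omega=0$ gives (ii).

The symbol of $\eta^*$ is $\phi_R\cdot(z-\zeta)$. Therefore
$$\langle\eta^*,T^n\eta^*\rangle=\int z^nU\,dm_R,\qquad U=\frac{(z-\zeta)^2}{|z-\zeta|^2}=\frac{z(z-\zeta)}{1-\zeta z}.$$
So $B_K=\int\operatorname{Re}\Psi\,dm_R$, where $\Psi=D_K^2U/(1-rz)$. This function has three properties, uniformly in $K$, $R\ge1$ and $\zeta$:

- $\int\Psi\,d\omega=0$, since $\Psi$ is analytic in the closed disc and vanishes at $0$.
- $|\Psi|\le CK^{-2}\delta^{-3}$ for $|\omega|\ge\delta$.
- $\int|\operatorname{Re}\Psi|\,d\omega\le C$.

To prove the third, write
$$|\operatorname{Re}\Psi|\le\operatorname{Re}\frac1{1-rz}+C\,\frac{|\operatorname{Im}D_K^2|+|\operatorname{Im}U|}{|\omega|}.$$
The first term has integral $1$. The others have bounded integrals because
$$|\operatorname{Im}D_K^2|\le C\min\big(K|\omega|,(K\omega)^{-2}\big),\qquad\frac{|\operatorname{Im}U|}{|\omega|}\le C+\frac{C(1-\zeta)}{\omega^2+(1-\zeta)^2}.$$

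Now replace $\beta(\omega,p)$ by $\beta(0,p)$ on $|\omega|<\delta$. The three properties give
$$B_K\le C\sup_{p,\,|\omega|<\delta}|\beta(\omega,p)-\beta(0,p)|+CK^{-2}\delta^{-3}.$$
This proves (iii). ∎

## 4. Proof of Theorem A

We apply Lemma 3 once in each coordinate direction. A *step function* is a real linear combination of indicators of bounded half-open boxes. For a step function or test function $g$ on $\mathbb R^n$, put
$$g_R(k)=R^{-n/2}\sum_yg(y/R)e^{ik\cdot y}.$$
For $n\ge1$, the measures $|g_R|^2dk$ converge weakly to $\|g\|_2^2\,\delta_0$, and $g_R\to0$ uniformly near $(\pi,\dots,\pi)$. The latter fact lets us ignore the finite mass of $m$ near $\boldsymbol\pi$. For $n=0$, $g$ is a constant.

**Step 1: non-zero frequencies.** Let $1\le n\le d-1$ and $k=(k',k'')\in\mathbb T^n\times\mathbb T^{d-n}$. Let $a(k')$ be bounded, vanish near $0$, and satisfy $a(-k')=\overline{a(k')}$. We claim that for every step function $g$ on $\mathbb R^{d-n}$,
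$$h[a(k')g_R(k'')]\Longrightarrow N\Big(0,\ \|g\|_2^2\int|a(k')|^2\rho(k',0)\,dk'\Big).\tag{4.1}$$
The variances converge by Proposition 2. We prove (4.1) by downward induction on $n$.

Take $j=n+1$ and write $g=\sum_i\mathbf 1_{I_i}\otimes g^i$ with consecutive intervals $I_i$. The variable $\eta^i=h[a\,g^i_R]$ lives on $\{x_j=0\}$. Lemma 4 applies to it with $\zeta=0$ and $\beta=\rho\mathbf 1_{a\ne0}$.

We check (i). If $n=d-1$, then $\eta^i$ does not depend on $R$, and its translates form an ergodic sequence by Lemma 1. If $n<d-1$, apply the induction hypothesis to linear combinations of its translates. The limit is a Gaussian sequence with a spectral density, and so is ergodic. In both cases Fejér's theorem gives
$$s^2=\|g^i\|_2^2\int|a(k')|^2\rho(k',0)\,dk'.$$

The variable in (4.1) is $\sum_iR^{-1/2}\sum_{t\in RI_i}\tau^t\eta^i$. Apply Lemma 3 to the leftmost interval, taking for $w$ the complex exponential of the remaining sums, and repeat. This proves (4.1).

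**Step 2: the last direction.** Take $j=1$ and $\zeta(p)=e^{-|p|}$. By Proposition 2,
$$\beta(k)=|1-\zeta z|^2\rho(k)$$
extends continuously to $k=0$, with value $\sigma^2$. This is where isotropy is used.

For a step function $g$ on $\mathbb R^{d-1}$, let $\eta=h[(1-\zeta z)g_R(p)]$. Its symbol is $(1-z)g_R+z(1-\zeta)g_R$, so it lives on the slab. Lemma 4 applies.

The symbol differs from $(1-z)\mathbf 1_{|\omega|>\delta}\,g_R$ by $O(\sqrt\delta)+o(1)$ in $L^2(m)$. So (4.1) with $n=1$ shows that $(\tau^t\eta)_t$ converges to the Gaussian sequence with spectral density $\|g\|_2^2\beta(\omega,0)$. Thus (i) holds with $s^2=\sigma^2\|g\|_2^2$.

Treating intervals one at a time as before, we find that for every step function $g$ on $\mathbb R^d$,
$$h[(1-\zeta z)g_R]\Longrightarrow N(0,\sigma^2\|g\|_2^2).\tag{4.2}$$

**Step 3: conclusion.** We have $X_R(f)=h[(1-\zeta z)Y_R]$, where
$$Y_R=\sum_i\frac{e^{ik_i}-1}{1-\zeta z}\,(f_i)_R .$$
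The fractions are bounded. Hence $R^{-d/2}Y_R(k/R)$, restricted to $[-\pi R,\pi R]^d$, converges in $L^2(\mathbb R^d)$ to
$$\hat u(k)=\frac{ik\cdot\hat f(k)}{|p|-i\omega}.$$
This is the Fourier transform of a real function $u$ with $\|u\|_2^2=\int|k\cdot\hat f|^2|k|^{-2}dk$. For any step function $g$ it follows that
$$\limsup_R\mathbb E\big|X_R(f)-h[(1-\zeta z)g_R]\big|^2\le C\|u-g\|_2^2 .$$
Let $g\to u$ and use (4.2). ∎

## 5. Equilibrium states

Normalise $\int e^{-V}=1$. For a random $h$ and a finite set $A\ni x_0$, let $S(A)$ be the entropy of $(h(x)-h(x_0))_{x\in A\setminus\{x_0\}}$. It is differential entropy if $\mathbb S=\mathbb R$. Put $W(A)=S(A)-\mathbb EH_A$. For connected $A$,
$$W(A)=\log Z(A)-\operatorname{Ent}(h|_A\mid\gamma_A),$$
where $\operatorname{Ent}$ is relative entropy.

If a connected graph $A$ is partitioned into pieces $A_i$, then
$$W(A)\le\sum_iW(A_i)+C\,\#\{\text{edges between different pieces}\}.\tag{5.1}$$
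Indeed, link the pieces by a tree of edges and use subadditivity of entropy. The entropy of an increment is at most its mean energy, and the other edges have energy at least $-C$.

By (5.1), the pressure $\mathsf p=\lim n^{-d}\log Z([0,n]^d)$ exists. It is finite: if $B'$ is a box $B$ doubled across a face $D$, then $Z(B)^2\le Z(B')Z(D)$, and $Z(D)\le C^{|D|}$. Put
$$J(A)=W(A)-\mathsf p|A|.$$
By (5.1) again, a translation-invariant $\mu$ is an equilibrium state exactly when
$$J(B)\ge-C|\partial B|\quad\text{for all boxes }B,\tag{5.2}$$
with $C=C(V,d)$.

Condition (5.2) is closed under weak limits, by lower semicontinuity of relative entropy. Conditioning on an invariant event preserves equilibrium, since relative entropy is affine up to an error $\log2$. By martingale convergence, almost every ergodic component of an equilibrium state is therefore an equilibrium state. Also $\mathbb EV(\nabla_ih(0))<\infty$, by the entropy inequality and $\int e^{-V/2}<\infty$.

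For even $L$, let $\mathbb T_L=\mathbb Z^d/2L\mathbb Z^d$. Let $\mathbb T_L'$ be the torus with periods $L(e_1\pm e_2)$ and $2Le_i$, $i\ge3$.

**Lemma 5.** *The measures $\gamma_{\mathbb T_L}$ and $\gamma_{\mathbb T'_L}$ are tight, and their limit points are equilibrium states. Limits of the former are RP for coordinate mirrors, and their increments have exponential tails. Limits of the latter are RP for the mirrors $\{x_1+x_2=n\}$.*

*Proof.* Each torus $\mathbb T$ is obtained from a possibly rotated box $B$ by doubling $d$ times along a pair of opposite faces. Translates of $B$ fill all but a fraction $O(1/L)$ of $\mathbb Z^d$. So $\log Z(B)\ge\mathsf p|B|-o(L^d)$ by (5.1).

Suppose a graph $G$ is doubled along $D$. Let $\psi$ be the unnormalised marginal density on $D$, so that $Z(G)=\int\psi$. The doubled graph has partition function $\int\psi^2e^{H_D}$. Since $V$ grows at least linearly, half the mass of $\psi$ lies where all differences are at most $L^C$. This set has volume $e^{o(L^d)}$. By Cauchy–Schwarz, the doubled partition function is at least $Z(G)^2e^{-o(L^d)}$.

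Thus $\log Z(\mathbb T)\ge\mathsf p|\mathbb T|-o(L^d)$. Cutting $\mathbb T$ into boxes with (5.1) gives (5.2) up to $o(1)$. This yields tightness and equilibrium. The stated reflection positivity follows by conditioning on two opposite mirrors.

Next we use the chessboard estimate [FILS, B] on $\mathbb T_L$. It bounds the mean of a product of functions on distinct unit cubes by the product of their norms. Here the norm of a function is the $|\mathbb T_L|$-th root of the mean of the product of all its reflections.

Let $\psi\ge0$ be even and put $q=2^{d-1}$. Reflecting $\psi(\nabla_eh)$ places $\psi^q$ on $|\mathbb T_L|/q$ edges, which form cycles of length $2L$. Drop one edge per cycle and extend the rest to a spanning tree. For any set $M$ of parallel edges we obtain
$$\mathbb E\prod_{e\in M}\psi(\nabla_eh)\le\Big[C\Big(\int\psi^qe^{-V}\Big)^{1-\frac1{2L}}\big(\sup\psi^qe^{-V}\big)^{\frac1{2L}}\Big]^{|M|/q}.\tag{5.3}$$
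Taking $\psi=\mathbf 1_{|s|>t}$ gives exponential tails, uniformly in $L$. ∎

Neither torus provides both families of mirrors. When phases coexist, a different argument is needed.

## 6. Planar equilibrium states are reflection positive

Let $d=2$ and let $\mu$ be an equilibrium state. We insert reflected strips into a sample of $\mu$ at random positions. If their positions could be detected, order $n$ insertions in a box of size $n$ would create more entropy than the partition function allows. So the strips cannot be detected, and this will force $\mu$ to be RP.

Fix an integer $\ell\ge1$ and $0<\varepsilon<1/(4\ell)$. Let $n\to\infty$ through multiples of $\ell$. Constants may depend on $\ell$, but not on $\varepsilon$ or $n$.

### 6.1. An upper bound

Let $A$ have rows $I_0,\dots,I_b$, which are intervals with consecutive ones overlapping. We claim that
$$\log Z(A)\le\mathsf p\sum_{y<b}\big(|I_y\cap I_{y+1}|-1\big).\tag{6.1}$$

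For an interval $I$, give its increments the product law with density $e^{-V}$. On the resulting $L^2$ space, let $K_I$ have the bounded symmetric kernel
$$K_I(\xi,\xi')=\int\prod_{x\in I}e^{-V(\xi'_x+s-\xi_x)}\,ds .$$
Then $Z(I\times[0,b])=(1,K_I^b1)$. By Cauchy–Schwarz, doubling a side of a rectangle at least squares its partition function. Iterating in both directions gives $Z(I\times[0,b])\le e^{\mathsf p(|I|-1)b}$. The kernel is non-negative, so $\|K_I\|\le e^{\mathsf p(|I|-1)}$. Finally $Z(A)\le\prod_y\|K_{I_y\cap I_{y+1}}\|$, which proves (6.1).

In particular, $J(A)\le Cn$ whenever such a set has perimeter $O(n)$.

### 6.2. Pleats

A *shape* is a set $\Lambda=\{(x,y):0\le y\le b,\ l_y\le x\le r_y\}$, where $l$ and $r$ are non-decreasing, $l_0=0$, $r_0=n$, $l_b\le n/4$ and $b\ge5n$. It is the region between two up-right lattice paths.

Let $\alpha\in\{e_2,\,e_1+e_2\}$ and $v_\alpha=2\ell\alpha/|\alpha|^2$. The *level* of $x$ is $\alpha\cdot x$. Edges join equal or consecutive levels. Subscripts on $J$ will denote sets of levels of $\Lambda$.

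Let $(\Lambda,h)$ be a random shape carrying a gradient field, and let $t\in\ell\mathbb Z\cap(2n,4n]$. Given $\Lambda$, form a Markov chain $h^1,h^2,h^3$ as follows:

- $h^1=h$;
- $h^2$ is a conditionally independent copy of $h^1$, given its restriction to level $t$;
- $h^3$ is a conditionally independent copy of $h^2$, given its restriction to level $t-\ell$.

The *pleat at $t$* is glued from three pieces:

1. $h^1$ on the levels $\le t$;
2. $h^2$ on the levels $[t-\ell,t]$, reflected in level $t$;
3. $h^3$ on the levels $\ge t-\ell$, translated by $v_\alpha$.

The pieces agree modulo constants on the levels they share.

For $\alpha=e_1+e_2$, the new region is again bounded by up-right paths, and $l_b$ grows by $\ell$. For $\alpha=e_2$ we restore monotonicity by trimming. We set the left endpoints of rows $t,\dots,t+2\ell$ to $l_t$, and the right endpoints of rows $t-\ell,\dots,t+\ell$ to $r_{t-\ell}$. This removes at most $2\ell(l_t-l_{t-\ell}+r_t-r_{t-\ell})$ sites, which is $O(1)$ on average over $t$. In both cases, $t$ and the new shape determine the old shape.

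Start from $\mu$ restricted to $[0,n]\times[0,5n]$. Make $\lfloor\varepsilon n\rfloor$ pleats at independent uniform levels $t$, alternating the two directions. Let $P_k$ be the law of $(\Lambda_k,h_k)$ after $k$ pleats. Each pleat uses the conditional laws of $P_k$, so the earlier levels are forgotten.

All the regions are shapes of perimeter $O(n)$, so there are at most $e^{Cn}$ of them. Given $t$, the increment on any edge is, up to sign, a copy of the increment on a specified edge at the previous step. Hence increments are tight, uniformly in $k$ and $n$, and have finite mean energy. Together with the lower bound below, this shows inductively that all entropies involved are finite.

### 6.3. Pleats cannot be located

Let $\mathcal I_k$ be the mutual information between $(\Lambda_{k+1},h_{k+1})$ and the level $t$ used to produce it from $P_k$.

**Lemma 6.** $\sum_k\mathcal I_k\le Cn$.

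*Proof.* Compute $J$ conditionally on the shape, and then average over shapes. Let $M_k$ be $J(\Lambda_k)$ plus the Shannon entropy of $\Lambda_k$. By (5.2) and (6.1),
$$M_0\ge-Cn,\qquad M_k\le Cn .$$

By conditional independence, the value of $J$ after a pleat at $t$, before trimming, is
$$J_{\le t}+J_{[t-\ell,t]}+J_{\ge t-\ell}-J_t-J_{t-\ell}.$$
By submodularity of entropy, this is at least $J(\Lambda)+g_t$, where
$$g_t=2J_{[t-\ell,t]}-J_t-J_{t-\ell}.$$
Applying submodularity at all the levels $2n,2n+\ell,\dots,4n$ gives
$$\sum_tg_t\ge2J(\Lambda)-(2J_{\le2n}-J_{2n})-(2J_{\ge4n}-J_{4n}).$$
Each bracket is the value of $J$ for one end of $\Lambda$ glued to a conditionally independent mirror copy of itself. So each is at most $Cn$ by (6.1).

There are $2n/\ell$ values of $t$, and trimming costs $O(1)$ on average by (5.1). Forgetting $t$ raises the joint entropy of shape and field by exactly $\mathcal I_k$. Therefore
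$$M_{k+1}\ge(1+\ell/n)M_k-C+\mathcal I_k .$$
Dropping $\mathcal I_k\ge0$ and iterating gives $M_k\ge-C'n$. Hence $M_{k+1}\ge M_k-C''+\mathcal I_k$. Summing over $k$ proves the lemma. ∎

Choose an even $k=k(n)$ with $\mathcal I_k+\mathcal I_{k+1}\le C/\varepsilon$. These two steps use both directions.

### 6.4. The local limit

Let $x$ be uniform in $\ell\mathbb Z^2\cap([n/3,n/2]\times[5n/2,3n])$. Let $\bar P_i$ be the law of $h_i(x+\cdot)$.

On any fixed finite window, $\bar P_{i+1}$ and $\bar P_i$ differ by $O(1/n)$ in total variation. Indeed, put $a(x)=\mathbb P(t\ge\alpha\cdot x)$. Up to $O(1/n)$, the law $P_{i+1}$ near $x$ is a mixture of $P_i$ near $x$ and $P_i$ near $x-v_\alpha$, with weights $a(x)$ and $1-a(x)$. Now average over $x$, using $a(x+v_\alpha)-a(x)=O(1/n)$.

So along a subsequence, $\bar P_k$, $\bar P_{k+1}$ and $\bar P_{k+2}$ have a common limit $\mu_\varepsilon$. It is invariant under $\ell\mathbb Z^2$. On each fixed window it is within $O(\varepsilon)$ of $\mu$ in total variation.

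Fix $\alpha$, and take whichever of the two steps has this direction. Pleat at $t=\alpha\cdot x$ and view everything from $x$. Along a further subsequence we obtain a triple $(h^1,h^2,h^3)$ of fields on $\mathbb Z^2$, each of law $\mu_\varepsilon$. The pleated field $h'$ equals

- $h^1$ on the levels $\le0$,
- $h^2\circ\theta$ on the levels $[0,\ell]$,
- $h^3(\cdot-v_\alpha)$ on the levels $\ge\ell$.

Here $\theta$ is the reflection in level $0$. The law $\nu_\alpha$ of $h'$ is invariant under $\ell\mathbb Z^2\cap\alpha^\perp$. We need three further facts.

**(a)** *$\nu_\alpha$ is absolutely continuous with respect to $\mu_\varepsilon$.*

Indeed, $\mathcal I_i$ is the average over $t$ of $\operatorname{Ent}(P_{i+1}(\cdot\mid t)\mid P_{i+1})$. The law of $\alpha\cdot x$ is at most $C$ times the uniform law of $t$. Monotonicity, convexity and lower semicontinuity of relative entropy give $\operatorname{Ent}(\nu_\alpha\mid\mu_\varepsilon)\le C/\varepsilon$.

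**(b)** *The pair $(h^1,h^2)$ is exchangeable, and $\mathbb E[F(h^1)F(h^2)]\ge0$ for real $F\in L^2(\mu_\varepsilon)$.*

**(c)** *For $F,G\in L^2(\mu_\varepsilon)$,*
$$\mathbb E|F(h^3)-F(h^1)|^2\le3\,\mathbb E|F(h^3)-G(h^1)|^2 .$$

For finite $n$ and fixed $x$, the two transitions of the chain are orthogonal projections $\Pi_1,\Pi_2$. This gives (b). For (c), put
$$\Delta=\|F\|^2-\|\Pi_1\Pi_2F\|^2=\|F-\Pi_2F\|^2+\|\Pi_2F-\Pi_1\Pi_2F\|^2 .$$
Then $\mathbb E|F(h^3)-G(h^1)|^2=\Delta+\|\Pi_1\Pi_2F-G\|^2$. This is at least $\Delta$, and is at most $3\Delta$ when $G=F$. Both (b) and (c) pass to the limit for bounded continuous local functions, and then extend to $L^2(\mu_\varepsilon)$ by density.

**Lemma 7.** *Let $F$ be bounded and $\tau_w$-invariant under $\mu_\varepsilon$, where $w\in\ell\mathbb Z^2$ and $\alpha\cdot w\ne0$. Then $F$ is $\tau_{v_\alpha}$-invariant.*

*Proof.* By (2.1), $F$ has versions $F_-$ and $F_+$ living on the levels $\le0$ and $\ge\ell$. They agree $\mu_\varepsilon$-a.s., hence $\nu_\alpha$-a.s. by (a). Evaluating them at $h'$ gives
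$$F(h^1)=(\tau_{-v_\alpha}F)(h^3).$$
By (c), applied to the pair $(\tau_{-v_\alpha}F,\,F)$, the right side equals $(\tau_{-v_\alpha}F)(h^1)$. ∎

Now let $\alpha'$ be the other direction, and let $w\ne0$ lie in $\ell\mathbb Z^2\cap\alpha^\perp$. The density $\varphi=d\nu_\alpha/d\mu_\varepsilon$ is $\tau_w$-invariant, and $\alpha'\cdot w\ne0$. Lemma 7, applied to truncations of $\varphi$, shows that $\varphi$ is $\tau_{v_{\alpha'}}$-invariant.

Since $\alpha\cdot v_{\alpha'}\neq0$, (2.1) shows that $\varphi$ lives on $\{\alpha\cdot x\le0\}$. On that half-plane $\nu_\alpha$ and $\mu_\varepsilon$ agree. Therefore $\varphi=1$ and $\nu_\alpha=\mu_\varepsilon$.

By (b), the restriction of $\mu_\varepsilon$ to the levels $[-\ell,\ell]$ is thus $\theta$-invariant and reflection positive. Letting $\varepsilon\to0$ gives the same for $\mu$. As $\ell$ is arbitrary, $\mu$ is RP for $\{x_2=0\}$ and $\{x_1+x_2=0\}$. These two reflections and the translations preserve $\mu$, and the group they generate carries these two mirrors to all the others. So $\mu$ is RP. ∎

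## 7. Non-degeneracy and the remaining proofs

**Lemma 8.** *Let $\mathbb S=\mathbb R$ and let $e^{-V}$ be continuous almost everywhere. If a limit $\mu$ of $\gamma_{\mathbb T_L}$ is RP, then $\sigma>0$ for a set of ergodic components of positive measure.*

*Proof.* We split off a smooth part of the weight, in the spirit of [ISV]. Choose an even $\chi\in C_c^\infty$, $\chi\ge0$, such that $a=\chi^{4q}$ satisfies $a\le e^{-V}$ and $\int(e^{-V}-a)\le\delta$.

On the torus, given $h$, mark each edge $e$ independently with probability $(1-ae^V)(\nabla_eh)$. By (5.3), any set $M$ of edges is marked with probability at most $(C\sqrt\delta)^{|M|/qd}$. For small $\delta$, the sizes of marked clusters therefore have exponential tails, uniformly in $L$.

Let $\xi_e=|(\log a)''(\nabla_eh)|$ on unmarked edges, and $\xi_e=0$ on marked ones. Since $|(\log a)''|\le C\chi^{-2}$, applying (5.3) with $\psi=\chi^{-4}ae^V$ gives $\mathbb E\xi_e^2\le C$.

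Let $\phi=\phi_0(\cdot/R)$ for a non-zero test function $\phi_0$. Let $\tilde\phi$ be constant on each marked cluster, equal there to the value of $\phi$ at a chosen point of the cluster. Put
$$X=\sum_e\nabla_e\phi\,\nabla_eh,\qquad D=\sum_{e\text{ unmarked}}(\log a)'(\nabla_eh)\,\nabla_e\tilde\phi .$$
Condition on the marks and integrate by parts in the direction $\tilde\phi$. The weights of marked edges do not change in this direction. Summation by parts and the tail bounds give, for large $R$,
$$-\mathbb E[XD]=\mathbb E\sum_e\nabla_e\phi\,\nabla_e\tilde\phi=\sum_e|\nabla_e\phi|^2+O(R^{d-3})\ge cR^{d-2},$$
$$\mathbb ED^2\le\sum_e\mathbb E\big[\xi_e|\nabla_e\tilde\phi|^2\big]\le CR^{d-2}.$$
Hence $R^{2-d}\,\mathbb EX^2\ge c'>0$. This passes to $\mu$ by the exponential tails.

By Proposition 2 and dominated convergence over the ergodic components, the left side tends to $\|\nabla\phi_0\|_2^2\,\mathbb E\sigma^2$. ∎

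**Proof of Theorem B.** Section 6 and Theorem A give the first part. Almost every ergodic component of a limit of $\gamma_{\mathbb T_L}$ is an equilibrium state with square-integrable increments, by Lemma 5. If $V\ge cs^2-C$, finite mean energy gives square-integrability. Lemma 8 gives the last claim. ∎

**Proof of Theorem C.** A unique equilibrium state is ergodic, has all the lattice symmetries, and is the limit along both families of tori. By Lemma 5 it satisfies the hypotheses of Theorem A.

For convex $V$, Sheffield [S, Chs. 8–9] proves that the surface tension is strictly convex in the interior of its domain. He also proves that if $\mathbb S=\mathbb R$ or $d=2$, each interior slope carries exactly one ergodic minimiser of the specific free energy. In both our cases the surface tension is even and $0$ is an interior slope. So every ergodic equilibrium state has slope $0$, and the equilibrium state is unique. Lemma 8 completes case (1).

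For case (2) we use two results on super-Gaussian potentials.

- On a finite graph with some heights pinned to $0$, the law of $|h|$ is positively associated [LO].
- If $V$ is delocalising, then $\mathbb Eh(0)^2\ge c\log n$ in $(-n,n)^2$ with zero boundary conditions, for large $n$. This is the effective temperature gap of [L].

Pin $h(0)=0$ on the torus. By the first result, also pinning all sites outside $x+(-n,n)^2$, where $n=\|x\|_\infty$, can only lower $\mathbb Eh(x)^2$. So in the limit $\mathbb E(h(x)-h(0))^2\ge c\log\|x\|_\infty$. On the other hand, Proposition 2 gives
$$\mathbb E(h(x)-h(0))^2=\int|e^{ik\cdot x}-1|^2\,dm=\Big(\frac{\sigma^2}\pi+o(1)\Big)\log|x| .$$
Hence $\sigma>0$. ∎

**Proof of Corollary D.** Take the infinite-volume state with all boundary spins aligned. It is translation invariant and ergodic, and it is the limit of boxes centred at any site; see [MMP] for the XY model. Every mirror contains a site, so the state is RP.

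In both cases $h$ is centred, so $m$ is its spectral measure. For $d\ge3$, divergences of test fields are dense among test functions in the norm $(\int|\hat\phi|^2|k|^{-2}dk)^{1/2}$. So Theorem A and Proposition 2 give convergence for all test functions.

For the Ising model, the bound $\mathbb E[h(0)h(x)]\ge c|x|^{2-d}$ for $d\ge5$ [DP] gives $\sigma>0$.

For the XY model, let $M$ be the magnetisation and $\beta$ the inverse temperature. Integration by parts under rotation of the spins by angles $\phi(x)$ gives the Mermin–Wagner inequality
$$M^2\Big(\sum f\phi\Big)^2\le\beta\,\mathbb E\Big(\sum fh\Big)^2\sum_e|\nabla_e\phi|^2 .$$
Taking $f=-\Delta\phi$ gives $\sigma^2\ge M^2/\beta$. ∎
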